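# Spherical sets avoiding orthonormal frames: the sharp constant and the sharp exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the largest measure of a subset of $S^{n-1}$ containing no orthonormal basis tends to $\operatorname{erf}(1/\sqrt2)=0.6826\ldots$, so an equatorial band is asymptotically extremal. We also show that, for all $2\le k\le n$, the largest measure of a set with no $k$ pairwise orthogonal vectors is $(1-1/k)^{n/2}$ up to a factor $O(\sqrt{n/k})$. The first proof uses absorption, and the second uses heat flow.

## 1. Introduction

Let $\mu$ be the uniform probability measure on $S^{n-1}$. Let $m(n,k)$ be the supremum of $\mu(A)$ over measurable sets $A$ with no $k$ pairwise orthogonal vectors, and put $m_n=m(n,n)$. For a standard Gaussian $g$, let
$$\kappa=\mathbb P(|g|\le1)=0.682689\ldots$$
There are two natural examples. For a unit vector $e_1$, the band $\{|\langle x,e_1\rangle|<n^{-1/2}\}$ contains no orthonormal basis, and its measure tends to $\kappa$. The double cap $\{|\langle x,e_1\rangle|>k^{-1/2}\}$ contains no $k$ pairwise orthogonal vectors, by Bessel's inequality.

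### Previous results

Averaging over random bases gives $m_n\le1-1/n$. Zakharov [Z] proved that $m_n\le c_0$ for an absolute constant $c_0<1$, with $c_0$ about $1-10^{-6}$. He also proved that
$$m(n,k)\le\exp\big(-c\min\{\sqrt n,\,n/k\}\big)$$
for a small absolute constant $c>0$. To my knowledge, these are the best previous bounds when $k$ is large.

For fixed $k$, exponential decay in $n$ follows from the work of Frankl and Wilson [FW] for $k=2$, and of Frankl and Rödl [FR] in general, with non-sharp exponents. A recent preprint of Ibiapina, Gomes, Pio, Belo and Ferreira [I] settles $k=2$ exactly by proving Kalai's double cap conjecture. In dimension three, Czifra et al. [C] prove $m_3\le7/11$ and report a construction of Williams and Constantin of measure about $0.6049$.

For regular simplices with pairwise inner product $t$, Castro-Silva, de Oliveira Filho, Slot and Vallentin [CS] give exponential bounds when $t>0$. Guruswami and Li [GL] give counting results that also cover $t\le0$.

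### New results

**Theorem 1.** We have
$$m_n=\kappa+O(n^{-1/3}).$$
Moreover, $m_n<0.99$ for every $n\ge2$.

Thus, in high dimension, Zakharov's theorem holds with every $c_0>\kappa$ and with no $c_0<\kappa$.

**Theorem 2.** For all $2\le k\le n$,
$$\frac15\sqrt{\frac kn}\,\Big(1-\frac1k\Big)^{n/2}\le m(n,k)\le19\sqrt{\frac nk}\,\Big(1-\frac1k\Big)^{n/2}.$$

This removes the $\sqrt n$ barrier in [Z] and identifies the correct exponent. For $k=2$ it is weaker than [I], which we do not use. For $k\ge3$ the sharp exponent appears to be new. The same proof covers negative inner products.

**Theorem 3.** Fix $k\ge2$ and $-\frac1{k-1}<t\le0$. Let $m(n,k,t)$ be the supremum of the measures of subsets of $S^{n-1}$ containing no $k$ vectors with all pairwise inner products equal to $t$. Then
$$\lim_{n\to\infty}m(n,k,t)^{1/n}=\sqrt{(1-t)(1-1/k)}.$$

We do not determine $m_n$ exactly, nor $\sup_n m_n$. The band is not exactly extremal when $n=3$.

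### Methods

For Theorem 1 we follow [Z] in choosing basis vectors one at a time, from the region where a certain quadratic form has a favourable sign. A sharp inequality for quadratic forms (Section 2) lets this process run at any density above $\kappa$. However, the density estimates deteriorate in the last few dimensions. We finish the basis using the absorbing method of Rödl, Ruciński and Szemerédi [RRS]. The main work is to show that absorbers exist (Section 4).

Theorems 2 and 3 are proved in Section 6, which is independent of Sections 2–5. The argument is in the spirit of heat-flow proofs of Brascamp–Lieb inequalities, such as [CLL].

## 2. A sharp inequality for quadratic forms

**Lemma 4.** Let $\lambda_1,\dots,\lambda_N$ be nonzero reals and let $g_1,\dots,g_N$ be independent standard Gaussians. Then
$$\mathbb P\Big(\sum_j\lambda_j(g_j^2-1)>0\Big)\ge1-\kappa.$$
Consequently, $\mu\{Q\le0\}\ge1-\kappa$ for every traceless quadratic form $Q$ on $\mathbb R^n$.

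For positive $\lambda_j$ this is due to Székely and Bakirov [SB]. We need arbitrary signs. We move a Fourier integral to a contour of constant phase, a device also used in [T].

*Proof.* The second statement follows from the first by diagonalising $-Q$; it is trivial if $Q=0$.

Using the principal logarithm, put
$$\varphi(w)=-\tfrac12\big(\log(1-w)+w\big),\qquad K(z)=\sum_j\varphi(\lambda_jz).$$
The function $K$ is holomorphic near $0$ and on the upper half-plane $\mathbb H$. The characteristic function of $X=\frac12\sum\lambda_j(g_j^2-1)$ is $e^{K(it)}$. On $\mathbb H$ we have
$$\operatorname{Im}K'(z)=\frac12\sum_j\frac{\lambda_j^2\operatorname{Im}z}{|1-\lambda_jz|^2}>0,$$
and
$$K(z)=-\frac N2\log|z|-\frac z2\sum_j\lambda_j+O(1)\qquad(|z|\to\infty).\tag{1}$$

*The contour.* Near $0$ we have $K(z)=cz^2+O(z^3)$ with $c>0$. So for small $s>0$ the equation $K(z)=-s$ has a smooth solution $z(s)\sim i\sqrt{s/c}$. Continue it by the differential equation $z'=-1/K'(z)$. Then $\operatorname{Im}z$ increases, and (1) prevents escape to infinity in finite time. Hence $z(s)\in\mathbb H$ exists for all $s>0$, with $K(z(s))=-s$ and $|z(s)|\to\infty$. Put $\omega(s)=\arg z(s)$, so that $\omega(0+)=\pi/2$.

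The Gil-Pelaez inversion formula states that
$$\mathbb P(X>0)=\frac12+\frac1\pi\int_0^\infty\operatorname{Im}e^{K(it)}\,\frac{dt}t.$$
Apply Cauchy's theorem to $e^{K(z)}dz/z$, joining $z(s)$ to $i|z(s)|$ by an arc centred at $0$, once for small $s$ and once for large $s$. The small arc contributes $o(1)$ because its angle tends to $0$. On the large arc $\operatorname{Re}z$ is monotone, so (1) gives
$$\operatorname{Re}K\le\max\{-s,\,-\tfrac N2\log|z(s)|\}+O(1)\to-\infty.$$
Therefore
$$\mathbb P(X>0)=\frac12+\frac1\pi\int_0^\infty e^{-s}\omega'(s)\,ds=\frac1\pi\int_0^\infty e^{-s}\omega(s)\,ds.\tag{2}$$
Let $z_1$ and $\omega_1$ correspond to $N=1$, $\lambda_1=1$, in which case (2) equals $1-\kappa$. It suffices to prove that $\omega\ge\omega_1$ pointwise.

*The comparison.* For $\theta\in(0,\pi)$ and $r\in\mathbb R$, put
$$I_\theta(r)=\operatorname{Im}\varphi(re^{i\theta}),\qquad J_\theta(r)=\cot\theta\cdot I_\theta(r)-\operatorname{Re}\varphi(re^{i\theta}).$$
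Both vanish at $r=0$. From $\varphi'(w)=w/(2(1-w))$ we get
$$I_\theta'(r)=\frac{r\sin\theta\,(2\cos\theta-r)}{2|1-re^{i\theta}|^2},\qquad J_\theta'(r)=\frac r{2|1-re^{i\theta}|^2}.$$
Thus $J_\theta\ge0$ on $\mathbb R$, and $J_\theta$ increases on $[0,\infty)$. Also, if $I_\theta(\rho)=0$ for some $\rho>0$, then $\theta<\pi/2$, $I_\theta'(\rho)<0$, and $I_\theta(r)>0$ for all nonzero $r<\rho$.

This applies to $\theta=\omega_1(s)$ and $\rho=|z_1(s)|$. The derivative $\omega_1'=\operatorname{Im}\big(-1/(z_1\varphi'(z_1))\big)$ has the sign of $\operatorname{Im}(z_1\varphi'(z_1))=\rho I'_\theta(\rho)<0$. Moreover, $\operatorname{Im}z_1=-\arg(1-z_1)<\pi$ while $|z_1|\to\infty$. So $\omega_1$ decreases from $\pi/2$ to $0$.

Now fix $s$ and put $\theta=\omega(s)$. We may assume $\theta<\pi/2$, so $\theta=\omega_1(s_1)$ for some $s_1$. With $\rho=|z_1(s_1)|$ we have $I_\theta(\rho)=0$ and $J_\theta(\rho)=s_1$. The nonzero numbers $r_j=\lambda_j|z(s)|$ satisfy $\sum_jI_\theta(r_j)=0$, so some $r_j$ is at least $\rho$. Hence
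$$s=\sum_jJ_\theta(r_j)\ge J_\theta(\rho)=s_1,$$
and $\omega(s)=\omega_1(s_1)\ge\omega_1(s)$. ∎

## 3. Hyperplane slices

Call a set *basis-free* if it contains no orthonormal basis. If $A$ is basis-free, so is $A\cup(-A)$. By inner regularity, it suffices to consider compact symmetric sets when bounding $m_n$. For a subspace $V$, let $\mu_V$ be the uniform probability measure on its unit sphere. Write $\bar h$ for the mean of a function $h$.

Let $n\ge3$, and let $(x,y)$ be a uniformly random orthonormal pair in $\mathbb R^n$. Put
$$x_\theta=x\cos\theta+y\sin\theta,\qquad y_\theta=-x\sin\theta+y\cos\theta=x_{\theta+\pi/2}.$$
Then $(x_\theta,y_\theta)$ is also a uniformly random orthonormal pair.

Define $T_\theta h(x)=\mathbb E[h(x_\theta)\mid x]$. This operator is self-adjoint. It acts on spherical harmonics of degree $d$ as multiplication by the Gegenbauer value
$$\mathbb E(\cos\theta+i\xi\sin\theta)^d,$$
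where $\xi$ is a coordinate of a uniform point of $S^{n-2}$ (see, for example, [GL, §2]). We have $\mathbb E\xi^2=1/(n-1)$ and $\mathbb E\xi^4=3/(n^2-1)$. For $d\ge2$ the eigenvalue has modulus at most $\cos^2\theta+\mathbb E\xi^2$. So for even $h$,
$$\|T_\theta h-\bar h\|_2\le\Big(\cos^2\theta+\frac1{n-1}\Big)\|h\|_2.\tag{3}$$
Put $R=T_{\pi/2}$, so that $Rh(x)=\int h\,d\mu_{x^\perp}$. The next lemma is Zakharov's selection step, with Lemma 4 as input.

**Lemma 5.** Let $A$ be a Borel set with $\mu(A)\ge\kappa+\varepsilon$, where $\varepsilon>0$, and let $h$ be a bounded even Borel function. There is a set $E\subseteq A$ with $\mu(E)\ge\varepsilon$ and
$$\frac1{\mu(E)}\int_ERh\,d\mu\ge\bar h-\frac3{n^2-1}\sqrt{\frac{1-\varepsilon}\varepsilon}\,\|h\|_2.$$

*Proof.* The degree-two component $Q$ of $h$ is a traceless quadratic form. The eigenvalue formula gives $Rh=\bar h-Q/(n-1)+r$, where $\bar r=0$ and $\|r\|_2\le\frac3{n^2-1}\|h\|_2$. Take $E=A\cap\{Q\le0\}$. Lemma 4 gives $\mu(E)\ge\varepsilon$. Cauchy–Schwarz gives $|\int_Er\,d\mu|\le\|r\|_2\sqrt{\mu(E)(1-\mu(E))}$, and the claim follows. ∎

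**Proof that $m_n<0.99$.** Put $b_n=1-m_n$. For $n\le25$ we have $\sqrt{b_n}\ge n^{-1/2}\ge1/5$.

Let $n\ge26$, and let $A$ be compact, symmetric and basis-free, with $\beta=1-\mu(A)\le1/25$. For every $x\in A$, the slice $A\cap x^\perp$ is basis-free in $x^\perp$. Lemma 5 with $h=-1_{A^c}$ and $\varepsilon=0.27$ therefore gives
$$b_{n-1}\le\beta+\frac{5\sqrt\beta}{n^2-1}\le\Big(\sqrt\beta+\frac{2.5}{n^2-1}\Big)^2.$$
Thus $\sqrt{b_n}\ge\min\{\frac15,\sqrt{b_{n-1}}-\frac{2.5}{n^2-1}\}$. Since
$$\sum_{n\ge26}\frac{2.5}{n^2-1}=\frac54\Big(\frac1{25}+\frac1{26}\Big)<\frac1{10},$$
we get $b_n>0.01$ for all $n$. ∎

## 4. Absorbers exist

Let $A\subseteq S^{n-1}$ be compact and symmetric. Say that **$y$ absorbs $x$** if $(x,y)$ is an orthonormal pair, $x\notin A$, $y\in A$, and $\operatorname{span}(x,y)$ has an orthonormal basis contained in $A$. This is a Borel relation, invariant under $x\mapsto-x$.

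**Proposition 6.** There are absolute constants $\delta\in(0,1)$ and $n_0$ such that, if $n\ge n_0$ and $2/3\le\mu(A)\le0.99$, then
$$\mathbb P(y\text{ absorbs }x)\ge\delta.$$

We will rotate $(x,y)$ so that $x$ crosses the boundary of $A$ while $y$ stays in $A$. Since $A$ may be very irregular, the angle must be adapted to $A$. Put
$$f=1_A,\qquad\eta(\theta)=\mathbb P\big(f(x)\ne f(x_\theta)\big).$$
This is the spherical analogue of the rotation sensitivity of Kindler and O'Donnell [KO], and we use its subadditivity as they do. The function $\eta$ is continuous, because translation is continuous in $L^1(SO(n))$.

Let $0<\theta\le\pi/2$, let $j\ge2$ be an integer, and let $0\le\vartheta\le\min\{\pi,j\theta\}$. Two points at spherical distance $\vartheta$ can be joined by $j$ steps of length exactly $\theta$. For $j=2$, use an isosceles triangle. For larger $j$, step towards the target along a great circle and use induction. Applying a random rotation to such a chain gives, for any bounded $h$,
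$$\|h(x)-h(x_\vartheta)\|_p\le j\,\|h(x)-h(x_\theta)\|_p\qquad(p=1,2).\tag{4}$$
In particular,
$$\eta(\vartheta)\le(2+\vartheta/\theta)\,\eta(\theta)\qquad(0\le\vartheta\le\pi).\tag{5}$$

**Lemma 7.** Let $0<\theta\le\pi/2$ and let $N\ge1$ be an integer. There is a random angle $\Theta\in[0,\min\{\pi,N\theta\}]$ such that the even function $\phi=\mathbb E\,T_\Theta f$ satisfies
$$\|f-\phi\|_1\le4\sqrt N\,\eta(\theta),\qquad\mathbb E\big(\phi(x)-\phi(x_\theta)\big)^2\le\frac{8\eta(\theta)}{\sqrt N}.$$

*Proof.* Consider the random walk with transition operator $S=(I+T_\theta)/2$. Let $\Theta$ be the distance between its positions at times $0$ and $N$. By rotation invariance, $\phi=S^Nf$.

We have $\mathbb E\cos\Theta=(\frac{1+\cos\theta}2)^N\ge1-N\theta^2/4$. Since $1-\cos\Theta\ge2\Theta^2/\pi^2$, it follows that $\mathbb E\Theta\le2\sqrt N\theta$. As $f$ is an indicator, $\|f-\phi\|_1=\mathbb E\,\eta(\Theta)$. So (5) gives the first bound.

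The spectrum of $S$ lies in $[0,1]$, where $s^{2N}(1-s)\le(1-s^N)/N$. Hence
$$\mathbb E\big(\phi(x)-\phi(x_\theta)\big)^2=4\langle f,S^{2N}(I-S)f\rangle\le\frac4N\langle f,f-\phi\rangle=\frac2N\|f-\phi\|_1.$$
The second bound follows from the first. ∎

*Proof of Proposition 6.* We choose absolute constants in this order: $N_1=1600^2$, then a large integer $N_2$, then a small $\eta_0>0$, and finally a large $n_0$.

*Choice of angle.* By (3),
$$\eta(\pi/2)=2\langle f,f-Rf\rangle\ge2\mu(A)(1-\mu(A))-\frac2{n-1}\ge0.01.$$
Since $\eta(0)=0$, there is $\theta\in(0,\pi/2)$ with $\eta(\theta)=\eta_0$. Applying (5) with $\vartheta=\pi/2$ gives $\theta\le500\eta_0$.

Let $\phi_1$ and $\Theta$ be given by Lemma 7 with $N=N_1$, and take $\Theta$ independent of $(x,y)$. Let $\phi_2$ be given by Lemma 7 with $N=N_2$.

*Points that are likely to cross.* Put $X=\{|f-\phi_1|\ge0.45\}$. If $f(x)\ne f(x_\theta)$, then $x\in X$, or $x_\theta\in X$, or $|\phi_1(x)-\phi_1(x_\theta)|>0.1$. The last event has probability at most $800\eta_0/\sqrt{N_1}=\eta_0/2$. Therefore
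$$\mu(X)\ge\eta_0/4.$$
Write $\mathbb P_X$ and $\mathbb E_X$ for conditioning on $x\in X$. Then
$$\mathbb P_X\big(f(x)\ne f(x_\Theta)\big)=\mathbb E_X|f(x)-\phi_1(x)|\ge0.45.\tag{6}$$

*The second vector rarely crosses.* Fix $\vartheta\in[0,\min\{\pi,N_1\theta\}]$. For an even function $h$ with $|h|\le1$, apply (3) at the angle $\vartheta+\pi/2$. Cauchy–Schwarz gives
$$|\mathbb E_Xh(y_\vartheta)-\bar h|\le\frac2{\sqrt{\eta_0}}\Big((500N_1\eta_0)^2+\frac1{n-1}\Big)\le0.005,\tag{7}$$
by the choice of $\eta_0$ and $n_0$. In particular, the case $\vartheta=0$ gives
$$\mathbb P_X(y\notin A)\le0.34.\tag{8}$$

Now take $h=|f-\phi_2|$. Its mean is at most $4\sqrt{N_2}\,\eta_0\le0.005$, so (7) gives $\mathbb E_Xh(y)+\mathbb E_Xh(y_\vartheta)\le0.02$. By Cauchy–Schwarz, (4) and Lemma 7,
$$\mathbb E_X|\phi_2(y)-\phi_2(y_\vartheta)|\le\frac2{\sqrt{\eta_0}}\,N_1\Big(\frac{8\eta_0}{\sqrt{N_2}}\Big)^{1/2}=\frac{\sqrt{32}\,N_1}{N_2^{1/4}}\le0.01,$$
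by the choice of $N_2$. The triangle inequality now gives
$$\mathbb P_X\big(f(y)\ne f(y_\vartheta)\big)\le0.03.\tag{9}$$

*Conclusion.* Combining (6), (8) and (9),
$$\mathbb P\big(f(x)\ne f(x_\Theta),\ y\in A,\ y_\Theta\in A\big)\ge0.08\,\mu(X)\ge\eta_0/50.$$
On this event, either $y$ absorbs $x$ or $y_\Theta$ absorbs $x_\Theta$. These two absorption events have the same probability, so we may take $\delta=\eta_0/100$. ∎

## 5. Proof of Theorem 1

Put $\gamma=\delta/32$. We show that a basis-free set of density above $\kappa$ produces a substantially denser one in a lower dimension.

**Proposition 8.** There is an absolute constant $C$ with the following property. Suppose that $0<\varepsilon\le\gamma$, that $\ell\ge C\varepsilon^{-2}$ and $n\ge C\ell/\varepsilon$ are integers, and that $m_n>\kappa+3\varepsilon$. Then $m_\ell\ge m_n+\gamma$.

*Proof.* Let $A\subseteq S^{n-1}$ be compact, symmetric and basis-free, with $\alpha=\mu(A)\ge\kappa+3\varepsilon$. It suffices to prove that $m_\ell\ge\alpha+\gamma$. Let $D_y$ be the set of points absorbed by $y$.

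**Step 1: reserve absorbers.** Put $M=\lceil8\ell/\delta\rceil$ and $\sigma=10/(n\sqrt\delta)$. If $C$ is large, then
$$M\sigma\le\varepsilon,\qquad n-M-1\ge n/2\ge\max\{n_0,\ell\}.$$
We choose orthonormal vectors $y_1,\dots,y_M\in A$ inductively. Write
$$W_j=\{y_1,\dots,y_j\}^\perp,\qquad u_j=\frac1M\sum_{i\le j}1_{D_{y_i}}.$$
We maintain the inequalities
$$\mu_{W_j}(A)\ge\alpha-j\sigma,\qquad\int u_j\,d\mu_{W_j}\ge j\Big(\frac\delta{2M}-\sigma\Big),\tag{10}$$
which hold for $j=0$.

Suppose they hold for some $j<M$. The set $A\cap W_j$ is basis-free in $W_j$, so $2/3\le\mu_{W_j}(A)\le0.99$. By Proposition 6 in $W_j$, the set of $y\in A\cap W_j$ with
$$\mu_{W_j\cap y^\perp}(D_y)\ge\delta/2$$
has $\mu_{W_j}$-measure at least $\delta/2$.

For each $h\in\{1_A,u_j\}$, apply (3) in $W_j$ and Chebyshev's inequality. The set of $y$ with $|Rh(y)-\bar h|>\sigma$ has measure at most $(2/(n\sigma))^2=\delta/25$. We can therefore choose $y_{j+1}$ in the first set and outside both exceptional sets. This gives (10) for $j+1$.

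Put $W=W_M$ and $D=\{u_M\ge\delta/8\}$. Since $0\le u_M\le1$ and $\int u_M\,d\mu_W\ge\delta/2-\varepsilon\ge\delta/4$, we obtain
$$\mu_W(A)\ge\alpha-\varepsilon,\qquad\beta:=\mu_W(D)\ge\delta/8=4\gamma.$$
The set $D$ is Borel, symmetric and disjoint from $A$. Each of its points is absorbed by at least $\ell$ of the vectors $y_i$.

**Step 2: descend to dimension $\ell$.** For a subspace $V\subseteq W$, define
$$\Psi(V)=\mu_V(A)-\gamma^{-2}\big(\mu_V(D)-\beta\big)^2.$$
Suppose that $\dim V=r>\ell$ and $\Psi(V)\ge\kappa+\varepsilon$. Put
$$b=\mu_V(D),\qquad h=1_A-2\gamma^{-2}(b-\beta)1_D,$$
so that $|h|\le2\gamma^{-2}$. With $R$ and means taken in $V$, every unit vector $x\in V$ satisfies
$$\Psi(V\cap x^\perp)-\Psi(V)=Rh(x)-\bar h-\gamma^{-2}\big(R1_D(x)-b\big)^2.$$
Since $\mu_V(A)\ge\kappa+\varepsilon$, Lemma 5 supplies a set $E\subseteq A\cap V$. Average the identity over $E$, using (3) for the last term. We find $x\in A\cap V$ with
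$$\Psi(V\cap x^\perp)-\Psi(V)\ge-\frac{6}{\gamma^2\sqrt\varepsilon\,(r^2-1)}-\frac1{\gamma^2\varepsilon(r-1)^2}\ge-\frac7{\gamma^2\varepsilon(r-1)^2}.$$
The sum of these losses over all $r>\ell$ is at most $7/(\gamma^2\varepsilon(\ell-1))$. This is at most $\varepsilon$ if $C$ is large.

Starting from $\Psi(W)\ge\alpha-\varepsilon$, we can therefore iterate, always keeping $\Psi\ge\alpha-2\varepsilon\ge\kappa+\varepsilon$. We reach an $\ell$-dimensional subspace $V\subseteq W$ such that $\Psi(V)\ge\alpha-2\varepsilon$ and $W\cap V^\perp$ has an orthonormal basis in $A$.

Since $\Psi(V)>0$, we have $|\mu_V(D)-\beta|\le\gamma$. Consequently,
$$\mu_V(A\cup D)\ge\alpha-2\varepsilon+3\gamma\ge\alpha+\gamma.$$

**Step 3: absorb.** Suppose that $A\cup D$ contains an orthonormal basis of $V$. Together with the chosen basis of $W\cap V^\perp$ and $y_1,\dots,y_M$, it forms an orthonormal basis of $\mathbb R^n$. At most $\ell$ of these vectors lie outside $A$, and all such vectors lie in $D$.

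Greedily assign to each such vector $v$ a different $y_i$ that absorbs it. Replace each pair $(v,y_i)$ by an orthonormal basis of the same plane contained in $A$. The result is an orthonormal basis of $\mathbb R^n$ contained in $A$, a contradiction.

Hence $(A\cup D)\cap V$ is basis-free in $V$, and $m_\ell\ge\alpha+\gamma$. ∎

**Proof of Theorem 1.** Let $m^*=\limsup m_n$. Suppose that $m^*>\kappa$, and fix $0<\varepsilon\le\gamma$ with $\kappa+3\varepsilon<m^*$. Apply Proposition 8 along a sequence with $m_n\to m^*$. It gives $m_\ell\ge m^*+\gamma$ for every large $\ell$, which is absurd. So $m^*\le\kappa$.

Now let $n$ be large, and take $\varepsilon=(2C^2/n)^{1/3}$ and $\ell=\lceil C\varepsilon^{-2}\rceil$. If $m_n>\kappa+3\varepsilon$, then Proposition 8 gives $m_\ell\ge\kappa+\gamma$. This is impossible for large $n$, because $\ell\to\infty$ and $m^*\le\kappa$. Thus $m_n\le\kappa+O(n^{-1/3})$.

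For the lower bound, the band has measure $\mathbb P(g_1^2<H)$, where $H=\frac1{n-1}\sum_{j=2}^ng_j^2$. This differs from $\kappa$ by at most
$$\mathbb E|\sqrt H-1|\le\mathbb E|H-1|\le\sqrt{2/(n-1)}.$$
The bound $m_n<0.99$ was proved in Section 3. ∎

## 6. Heat flow and the sharp exponent

**Proposition 9.** Let $k\ge2$ and $n\ge k+5$, and put
$$q=\frac{n-k}2-2,\qquad B=\Big(\frac{e(n-1)}{k-1}\Big)^{(k-1)/2}.$$
Let $p_1,\dots,p_k\in S^{n-1}$ have Gram matrix $G$ with least eigenvalue $\lambda>0$. If $A$ has measure $\alpha\in(0,1)$ and contains no rotated copy of $\{p_1,\dots,p_k\}$, then
$$\big(k(1-\alpha^{1/q})\big)^{-q}\le\frac{k\log(1/\alpha)}{eq}\cdot\frac B{\lambda^{q+1}}.\tag{11}$$

*Proof.* Let $\Delta$ be the Laplace–Beltrami operator of the sphere, and put $f=f_\tau=e^{\tau\Delta}1_A$. For $\tau>0$ this function is smooth and $0<f<1$. Put $w=f^{-1/q}>1$. The chain rule gives
$$\partial_\tau w=\Delta w-(q+1)\frac{|\nabla w|^2}w,\qquad\frac{|\nabla w|^2}{w^{q+2}}=\frac{|\nabla f|^2}{q^2f}.\tag{12}$$

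Let $U\in SO(n)$ be Haar distributed. Write $x_i=Up_i$, $w_i=w(x_i)$ and $v_i=\nabla w(x_i)\in x_i^\perp$. Fix $a\in(0,1)$, and define
$$F=a+\sum_{i=1}^k(w_i-1),\qquad Z(\tau)=\mathbb E\,F^{-q}.$$

*Endpoints.* For every $U$, some $x_i$ lies outside $A$. Also $F\ge aw_i$ for every $i$. Hence
$$Z(\tau)\le ka^{-q}\int_{A^c}f_\tau\,d\mu\longrightarrow0\qquad(\tau\to0).$$
As $\tau\to\infty$, we have $f_\tau\to\alpha$ uniformly, so $Z(\tau)\to\big(a+k(\alpha^{-1/q}-1)\big)^{-q}$.

*The derivative.* For $b<c$, let $L_{bc}$ be differentiation along $U\mapsto\exp\big(s(e_be_c^T-e_ce_b^T)\big)U$ at $s=0$. These operators are skew-adjoint for Haar measure. On functions of $x_i$, the operator $\sum_{b<c}L_{bc}^2$ acts as $\Delta$. Using (12) and integrating by parts,
$$Z'=q(q+1)\,\mathbb E\Big[F^{-q-2}\Big(F\sum_i\frac{|v_i|^2}{w_i}-\sum_{b<c}(L_{bc}F)^2\Big)\Big].\tag{13}$$

The numbers $L_{bc}F$ are the entries of the skew-symmetric matrix $\Omega=\sum_i(v_ix_i^T-x_iv_i^T)$. Let $\Pi$ be the orthogonal projection onto $\{x_1,\dots,x_k\}^\perp$. In the Hilbert–Schmidt norm,
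$$\sum_{b<c}(L_{bc}F)^2=\tfrac12\|\Omega\|^2\ge\|\Pi\Omega(I-\Pi)\|^2=\sum_{i,j}G_{ij}\langle\Pi v_i,\Pi v_j\rangle\ge\lambda\sum_i|\Pi v_i|^2.$$
Put $s_i=F/w_i$ and $Y_i=|\Pi v_i|^2/|v_i|^2$; terms with $v_i=0$ are omitted below. Then (13) gives
$$Z'\le q(q+1)\sum_i\mathbb E\Big[\frac{|v_i|^2}{w_i^{q+2}}\cdot\frac{s_i-\lambda Y_i}{s_i^{q+2}}\Big].$$
For $y>0$, the function $s\mapsto(s-y)s^{-q-2}$ on $(0,\infty)$ is maximised at $s=\frac{q+2}{q+1}y$. Its maximum is at most $y^{-q-1}/(e(q+1))$. Therefore
$$Z'\le\frac q{e\lambda^{q+1}}\sum_i\mathbb E\Big[\frac{|v_i|^2}{w_i^{q+2}}\,Y_i^{-q-1}\Big].\tag{14}$$

*Averaging over the other vectors.* Condition on $x_i$. This fixes $v_i$ and $w_i$, while the range of $\Pi$ is a uniformly random $(n-k)$-dimensional subspace of $x_i^\perp$. So $Y_i$ has the beta distribution with parameters $\frac{n-k}2=q+2$ and $\nu=\frac{k-1}2$. Hence
$$\mathbb E[Y_i^{-q-1}\mid x_i]=\frac{\Gamma(q+2+\nu)}{\Gamma(q+2)\,\Gamma(\nu+1)}\le\frac{(q+2+\nu)^\nu}{(\nu/e)^\nu}=B.$$
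Here we used $(\log\Gamma)'(s)\le\log s$ and $\Gamma(\nu+1)\ge(\nu/e)^\nu$. By (12) and (14),
$$Z'(\tau)\le\frac{kB}{eq\lambda^{q+1}}\int\frac{|\nabla f_\tau|^2}{f_\tau}\,d\mu=\frac{kB}{eq\lambda^{q+1}}\cdot\frac d{d\tau}\int f_\tau\log\frac1{f_\tau}\,d\mu.$$
The last integral tends to $0$ as $\tau\to0$, and to $\alpha\log(1/\alpha)$ as $\tau\to\infty$. Integrate over $\tau\in(0,\infty)$, let $a\to0$, and divide by $\alpha$. This gives (11). ∎

We record one simplification. Since $\lambda\le1$, the condition $\alpha\ge(1-\lambda/k)^q$ implies
$$\frac{k\log(1/\alpha)}{eq}\le\frac ke\log\frac k{k-1}<1.$$
Under that condition, (11) gives
$$\big(k(1-\alpha^{1/q})\big)^{-q}\le B\lambda^{-q-1}.\tag{15}$$

**Proof of Theorem 2.** *Upper bound.* If $n\le k+4$, the claimed bound is at least $19(1-1/k)^{k/2+2}\ge19/8$, so there is nothing to prove.

Otherwise, let $A$ have no $k$ pairwise orthogonal vectors, and write $\alpha=\mu(A)=u^q$. Averaging over rotations shows that $\alpha<1$. Suppose that $u\ge1-1/k$. The AM–GM inequality gives
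$$k(1-u)\Big(\frac{ku}{k-1}\Big)^{k-1}\le1.$$
Together with (15) for $\lambda=1$, this yields $\big(\frac{ku}{k-1}\big)^{q(k-1)}\le B$. Hence
$$\alpha\le B^{1/(k-1)}(1-1/k)^q.$$
This inequality is also true when $u<1-1/k$, because $B\ge1$. It follows that
$$\alpha\le\sqrt{\frac{en}k}\,\Big(1-\frac1k\Big)^{-(k+5)/2}\Big(1-\frac1k\Big)^{n/2}.$$
Finally, $\sqrt e\,(1-1/k)^{-(k+5)/2}\le\sqrt e\,2^{7/2}<19$.

*Lower bound.* The double cap has measure
$$2c_n\int_{k^{-1/2}}^1(1-s^2)^{(n-3)/2}\,ds,\qquad c_n=\frac{\Gamma(n/2)}{\sqrt\pi\,\Gamma((n-1)/2)}.$$
We have $c_n\ge\sqrt n/5$: indeed $c_2=1/\pi$, and log-convexity of $\Gamma$ gives $c_n\ge\sqrt{(n-2)/(2\pi)}$ for $n\ge3$. On the range of integration,
$$-\frac d{ds}\,\frac{(1-s^2)^{(n-1)/2}}s=(n-2+s^{-2})(1-s^2)^{(n-3)/2}\le2n(1-s^2)^{(n-3)/2}.$$
So the measure is at least $\frac15\sqrt{k/n}\,(1-1/k)^{(n-1)/2}$, which implies the claim. ∎

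**Proof of Theorem 3.** The least eigenvalue of the Gram matrix is $\lambda=1+(k-1)t$, and
$$1-\lambda/k=(1-t)(1-1/k).$$
The vectors in any copy of the configuration have a sum of length $\sqrt{k\lambda}$. So the cap $\{\langle x,e_1\rangle>\sqrt{\lambda/k}\}$ contains no copy. Its measure is $(1-\lambda/k)^{n/2+o(n)}$, which gives the lower bound.

Conversely, let a set of measure $\alpha$ contain no copy. Either $\alpha^{1/q}<1-\lambda/k$, or (15) gives
$$\alpha^{1/q}\le1-\frac\lambda k\Big(\frac\lambda B\Big)^{1/q}.$$
For fixed $k$, the quantity $B$ grows polynomially in $n$, and $q\sim n/2$. In both cases $\alpha^{2/n}\le1-\lambda/k+o(1)$, as required. ∎
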